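# Strata of differentials of large genus are not affine

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stratum of abelian or quadratic differentials parametrizes the differentials with prescribed orders of zeros and poles. We prove that, in sufficiently large genus, a connected component of a projectivized stratum is an affine variety only if it is hyperelliptic. The bound on the genus does not depend on the singularities. The main step shows that the projectivized principal stratum of holomorphic abelian differentials of large genus has no nonconstant regular function. It compares Teichmüller curves with complete families of nodal curves in strata having more and more double zeros. The general case follows by degeneration, using the existence of differentials with prescribed residues. As an application, we determine the effective cone of the projectivized Hodge bundle over $\mathcal M_g$ in large genus.

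**Contents.** 1. Introduction. 2. Background and toolbox. 3. Two obstructions. 4. The principal stratum. 5. Differentials with arbitrary singularities. 6. Applications.

## 1. Introduction

On a compact Riemann surface $X$ of genus $g$, an *abelian differential* is a meromorphic section of $K_X$, and a *quadratic differential* is a meromorphic section of $K_X^{2}$. Prescribing the orders of the zeros and poles defines a *stratum*. The connected components of the strata are classified [KZ03, Lan08, Boi15, CG22], and Gendron and Tahar have determined which residues occur in each of them [GT21a, GT21b]. This article concerns the global geometry of these spaces, and addresses the following question.

> *Is the space of differentials with prescribed singularities, taken up to scale, an affine variety?*

The question is studied in [Che19]. The answer is positive in genus zero, for hyperelliptic components, and for various strata of low genus [LM14, Che19]. A positive answer for all holomorphic strata would give Looijenga's conjectural bound $g-2$ for the coherent cohomological dimension of $\mathcal M_g$ (see [Mon17]). To our knowledge, no stratum was known not to be affine.

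### 1.1. Definitions

Let $k\in\{1,2\}$, and let $\mu=(m_1,\dots,m_n)$ be a list of nonzero integers of sum $k(2g-2)$. The stratum $\Omega^k\mathcal M_g(\mu)$ parametrizes the sections of $K_X^k$ whose singularities have orders $\mu$. For $k=2$ we require them to be *primitive*, that is, not squares of abelian differentials. The quotient by $\mathbb C^*$ is denoted by $\mathbb P\Omega^k\mathcal M_g(\mu)$. The word *affine* refers to coarse moduli spaces, while line bundles are taken on stacks.

The *principal stratum* is $\Omega\mathcal M_g(1^{2g-2})$. A function $F$ on it has *degree* $d$ if $F(X,c\omega)=c^dF(X,\omega)$.

Let $E$ be the Hodge bundle and $\lambda=\det E$. Let $\mathbb P_g\to\mathcal M_g$ be the bundle of lines in $E$, and put $H=c_1(\mathcal O(1))$. The *discriminant* $D\subset\mathbb P_g$ is the divisor of differentials with a multiple zero. A *form of weight* $(a,b)$ is a regular section of $\lambda^a\otimes\mathcal O(b)$ on $\mathbb P_g$, or equivalently of $\lambda^a\otimes\operatorname{Sym}^bE^\vee$ on $\mathcal M_g$.

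### 1.2. Arbitrary singularities

**Theorem 1.1.** *There is an integer $g_0$ with the following property. For every $g\ge g_0$, every $k\in\{1,2\}$ and every $\mu$, a connected component of $\mathbb P\Omega^k\mathcal M_g(\mu)$ is affine if and only if it is hyperelliptic.*

### 1.3. The principal stratum

For the principal stratum, affineness fails as strongly as possible.

**Theorem 1.2.** *There is an integer $\gamma$ such that, for $g\geq\gamma$, every regular function of positive degree on $\Omega\mathcal M_g(1^{2g-2})$ is zero, and every regular function on $\mathbb P\Omega\mathcal M_g(1^{2g-2})$ is constant.*

This follows from a sharp bound on the weights of forms.

**Theorem 1.3.** *For $g\ge\gamma$, every nonzero form of weight $(a,b)$ satisfies $4b\le(g-1)a$. Equality holds only if its divisor is a multiple of $D$.*

We obtain Theorem 1.1 with $g_0=3\gamma-1$. The constant $\gamma$ given by the proof is extremely large, and we make no attempt to estimate it. We do not decide whether the strata are Stein, or whether projectivized holomorphic strata contain complete curves.

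### 1.4. Applications

**Corollary 1.4.** *For $g\ge\gamma$, the cone of effective divisors of $\mathbb P_g$ is spanned by $\lambda$ and $D$, and no multiple of $D$ moves.*

**Corollary 1.5.** *For $g\ge g_0$, no non-hyperelliptic component of an unprojectivized stratum $\Omega^k\mathcal M_g(\mu)$ is affine.*

### 1.5. Links with other work

Gendron proved that unprojectivized holomorphic strata contain no complete curve [Gen20]. Mondello bounded the Dolbeault cohomological dimension of their projectivizations by $g$ [Mon17]. Another expected property of strata, asphericity, was recently disproved in [CHQY26].

The class of $D$ was computed by Korotkin and Zograf [KoZ11]. Gheorghita [Ghe21] and Chen [Che24] used Teichmüller curves to show that collision divisors such as $D$ are extremal over $\overline{\mathcal M}_g$. We use Teichmüller curves in the same way, following [CM12]. Alone they cannot give Theorem 1.2, because a function on the stratum may have poles at their cusps. The idea of following a section along nested collision loci is borrowed from the study of diagonals in symmetric products of curves [Kou93].

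The case of infinite area calls for a warning. It is stated in [Che24] that strata with a pole of order at least $k$ are affine, and Theorem 1.1 contradicts this statement in large genus. The relations between tautological classes do make an ample line bundle of $\overline{\mathcal M}_{g,n}$ trivial on such a stratum. This shows that the stratum is quasi-affine, which is compatible with Theorem 1.1. It does not imply affineness: the complement of the origin in $\mathbb C^2$ has the same property inside the blown-up projective plane, where its boundary is also a divisor.

### 1.6. Organization of this article

The proof of Theorem 1.2 rests on the following mechanism. A function of positive degree on a stratum has a pole along the nodal boundary, as one sees on Teichmüller curves. This pole forces another one along the locus where two simple zeros collide, as one sees on complete families of nodal curves. The leading coefficient along that locus is a function of larger degree, on a stratum with one more double zero. At the $j$-th step the degree gains an amount of order $1/j$. But the degree stays bounded, because Siegel–Veech constants are bounded in large genus. The divergence of the harmonic series gives a contradiction.

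Section 2 collects the tools, and Section 3 proves the two inequalities just described. Section 4 combines them to prove Theorems 1.2 and 1.3. Section 5 proves Theorem 1.1 by degenerating an arbitrary stratum to a principal one. The applications are proved in Section 6.

## 2. Background and toolbox

Throughout, $g\ge4$. We write $\Delta_0,\Delta_1,\dots$ for the boundary divisors of $\overline{\mathcal M}_g$, and $\delta_0$ for the class of $\Delta_0$.

### 2.1. The discriminant

Let $K$ be the relative canonical class of the universal curve over $\mathbb P_g$. The $1$-jet of the tautological differential vanishes exactly at the multiple zeros. It is a section of a bundle with $c_2=(H+K)(H+2K)$. Pushing forward and using $\kappa=12\lambda$ gives the relation of [KoZ11]:
$$[D]=24\lambda+(6g-6)H\quad\text{in }\operatorname{Pic}(\mathbb P_g)\otimes\mathbb Q .$$
We fix an integer $N\geq1$ and a form $\tau$ of weight $(24N,(6g-6)N)$ with divisor $ND$.

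### 2.2. Differentials with double zeros

In the projectivized Hodge bundle over $\overline{\mathcal M}_g$, let $\mathbb P^\circ$ be the open set of differentials with nonzero residue at every node. Such curves have no separating node.

For $0\le j\le g-2$, put $\mu_j=(2^j,1^{2g-2-2j})$. Let $S_j\subset\mathbb P^\circ$ be the locus where the zeros have orders $\mu_j$. Let $S_j^0\subset S_j$ and $S_j^1\subset S_j$ be the loci of curves with no node and with exactly one node. The strata of type $\mu_j$ in genus $g$ and of type $(\mu_j,-1,-1)$ in genus $g-1$ are connected [KZ03, Boi15]. Hence $S^0_j$ and $S_j^1$ are irreducible. The divisor $D$ is the closure of $S_1^0$.

**Lemma 2.1.** *At a point of $S_j$ with $q$ nodes and double zeros $x_1,\dots,x_j$, there is a local coordinate system of $\mathbb P^\circ$ containing functions $s_1,\dots,s_q,t_1,\dots,t_j$ such that:*

- *the $l$-th node persists exactly on $\{s_l=0\}$;*
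- *the $i$-th double zero persists exactly on $\{t_i=0\}$.*

*In particular $S_j$ is smooth, and its nodal locus is a normal crossing divisor in which $S^1_j$ is dense. The normal bundle of $S_j$ is $\mathcal N=\bigoplus_iK_{x_i}\otimes\mathcal O(1)$, the projection to $\mathcal N$ being evaluation of the variation of the differential at the $x_i$.*

*Proof.* Near a node, the universal curve has equation $zw=s_l$. Near a double zero, the Weierstrass preparation theorem writes the differential as a unit times $(z^2+t_i)\,dz$, for a suitable relative coordinate $z$. It suffices to construct a holomorphic family through the given point on which these functions are coordinates.

At a node, write the differential as $r\,dz/z$ and $-r\,dw/w$ on the two branches, and plumb by $zw=s$. At a double zero, write it as $\zeta^2d\zeta$, remove a small disc, and glue in a disc carrying $(z^2+t)\,dz$ by means of $\zeta^3=z^3+3tz$. These operations take place in disjoint regions and give the required family.

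Finally, the Lie derivative of a differential along a vector field vanishes at a double zero. So the variation of the differential at $x_i$ is well defined, and it is a nonzero multiple of $dt_i$. ∎

### 2.3. Teichmüller curves

**Lemma 2.2.** *Fix $j$, and let $g$ be large enough in terms of $j$. For every proper closed subvariety $Z\subset S_j^0$, there is a smooth complete curve $C\to S_j$ that meets $S_j^0\setminus Z$ and has the following properties. Put $\eta=-H\cdot C$ and $\delta=\delta_0\cdot C$.*

1. *The zeros are given by sections over $C$, and $K_{x_i}$ has degree $\eta/3$ at each double zero.*
2. *We have $24\,\lambda\cdot C=\big(6g-6-\tfrac23j\big)\eta+2\delta$.*
3. *We have $0<\delta\le20\eta$.*

*Proof.* Take a Teichmüller curve in $S_j^0$. Let $C$ be a finite cover of its compactification over which the family is stable and the zeros are sections $z_i$, of orders $m_i$. At a cusp, the differential has a simple pole at each node and keeps its zeros, so $C$ maps to $S_j$. Moreover $\eta>0$ and $\delta>0$. For these facts see [CM12, §4].

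The relative dualizing sheaf is the pullback of $\mathcal O(-1)$ twisted by $\sum m_iz_i$. By adjunction, $\deg K_{z_i}=\eta/(m_i+1)$. Therefore
$$\kappa\cdot C=\eta\sum_i\frac{m_i(m_i+2)}{m_i+1}=\Big(3g-3-\frac j3\Big)\eta .$$
With $12\lambda=\kappa+\delta_0$ on $C$, this proves (1) and (2).

The ratio $\lambda\cdot C/\eta$ is the sum of the nonnegative Lyapunov exponents. The formula of Eskin, Kontsevich and Zorich [EKZ14, Theorem 1] expresses this sum as
$$\frac1{12}\sum_i \frac{m_i(m_i+2)}{m_i+1}+\frac{\pi^2}3c_{\rm area},$$
where $c_{\rm area}$ is the area Siegel–Veech constant. Hence $\delta/\eta=4\pi^2c_{\rm area}(C)$.

Square-tiled surfaces are dense in $S^0_j$. There are countably many proper affine invariant submanifolds, each closed and nowhere dense [EMM15]. So we can choose Teichmüller curves $C_1,C_2,\dots$ such that $C_l$ lies neither in $Z$ nor in any of the first $l$ of these submanifolds. By [EMM15, Theorem 2.3], their invariant probability measures converge to the Masur–Veech measure.

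By the Kontsevich–Forni formula (see [EKZ14]), the sum of the exponents is the integral of a bounded continuous function. Thus $c_{\rm area}(C_l)$ tends to the constant $c_{\rm area}$ of the stratum. For connected strata, that constant tends to $1/2$ as $g\to\infty$ [Agg19, CMSZ20]. Since $2\pi^2<20$, (3) holds for $g$ and then $l$ large enough. ∎

### 2.4. Complete families of nodal curves

Let $X'$ be a non-hyperelliptic curve of genus $g-1$, and let $x_1,\dots,x_j$ be distinct points of $X'$. The map $(y,y')\mapsto y-y'$ from $X'\times X'$ to the Jacobian contracts the diagonal and embeds its complement. Take a general hyperplane section of the image. By Bertini's theorem it is a smooth irreducible complete curve $B\subset X'\times X'$ such that:

- $B$ avoids the diagonal and the points $(x_i,x_l)$;
- $B$ is transverse to the curves $\{x_i\}\times X'$ and $X'\times\{x_i\}$;
- $B$ meets any dense open set given in advance.

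Gluing $y$ to $y'$ gives a family of one-nodal curves over $B$. Let $\beta>0$ be the sum of the degrees of the two projections $y,y'\colon B\to X'$.

**Lemma 2.3.** *The bundle $E|_B$ is an iterated extension of trivial line bundles, and $\delta_0\cdot B=-(2g-4)\beta$.*

*Proof.* The residue at $y$ gives an exact sequence $0\to H^0(K_{X'})\otimes\mathcal O_B\to E|_B\to\mathcal O_B\to0$. The restriction of $\mathcal O(\delta_0)$ to $B$ is $y^*T_{X'}\otimes y'^*T_{X'}$. ∎

## 3. Two obstructions

In this section, $G$ is a nonzero form of weight $(a,b)$.

### 3.1. Leading terms

We first prove a version of the Koecher principle.

**Lemma 3.1.** *The form $G$ extends regularly over $\overline{\mathcal M}_g\setminus\bigcup_{i\ge1}\Delta_i$.*

*Proof.* Let $e\in\mathbb Z$ be the order of $G$ along $\Delta_0$. Its leading coefficient restricts, on a general curve $B$ as in Section 2.4, to a nonzero section of $\lambda^a\otimes\operatorname{Sym}^bE^\vee\otimes\mathcal O(-e\delta_0)$. By Lemma 2.3, this bundle is an iterated extension of line bundles of degree $e(2g-4)\beta$. Hence $e\ge0$. ∎

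Let $M_j$ be the multiplicity of $G$ along $S_j$. Thus $M_0=0$ and $M_j\le M_{j+1}$. The terms of degree $M_j$ in $t_1,\dots,t_j$ define a nonzero regular section
$$\sigma_j\in H^0\big(S_j,\ \lambda^a\otimes\mathcal O(b)\otimes\operatorname{Sym}^{M_j}\mathcal N^\vee\big).$$
Let $e_j\ge0$ be the order of vanishing of $\sigma_j$ along $S^1_j$.

### 3.2. The obstruction from Teichmüller curves

**Proposition 3.2.** *If $g$ is large enough in terms of $j$ alone, there is $c_j\in(0,20]$ such that*
$$b-\frac23M_j-\frac a{24}\Big(6g-6-\frac23j\Big)\ \le\ c_j\Big(\frac a{12}-e_j\Big).$$

*Proof.* Apply Lemma 2.2, taking for $Z$ the zero locus of $\sigma_j$. On $C$, the bundle $\mathcal N^\vee$ is a sum of line bundles of degree $\eta-\eta/3=2\eta/3$. So $\sigma_j|_C$ is a nonzero section of a sum of line bundles of degree
$$a\,\lambda\cdot C-b\eta+\tfrac23M_j\eta .$$
By Lemma 2.1, $\sigma_j$ is divisible by $(s_1\cdots s_q)^{e_j}$ near each cusp. The degree above is therefore at least $e_j\delta$. Substitute Lemma 2.2(2), and put $c_j=\delta/\eta$. ∎

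### 3.3. The obstruction from nodal curves

**Proposition 3.3.** *If $g\ge4j+8$, then*
$$(M_{j+1}-M_j)\big((12j+4)g-8j^2-20j-8\big)\ \le\ 2j(b-M_j)+(2g-4+2j)\,e_j .$$

*Proof.* Write $M=M_j$ and $e=e_j$. We construct an effective divisor on a projective bundle over $B$ and intersect it with a power of a nef class.

**Step 1: linear systems.** A general curve $X'$ of genus $g-1$ has gonality greater than $2j+3$. We only use curves with this property.

Let $y\ne y'$, and let $A$ be an effective divisor of degree at most $2j+3$. By Serre duality, the cokernel of the restriction of $H^0(K_{X'}+y+y')$ to $A$ is dual to $H^0(A-y-y')$. Since $h^0(A)=1$, we obtain:

(∗) *The divisor $A$ imposes independent conditions on $H^0(K_{X'}+y+y')$ unless $A\ge y+y'$. In that case the corank is one.*

Put $\Xi=x_1+\dots+x_j$. Suppose that $y,y',x$ and the $x_i$ are distinct. By (∗), the systems
$$|K_{X'}+y+y'-2\Xi|\quad\text{and}\quad|K_{X'}+y+y'-2\Xi-2x|$$
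have no base points. By Bertini's theorem, their general members define points of $S_j^1$ and $S^1_{j+1}$ respectively. In particular, $X'$ has the required gonality on a dense open subset of $S^1_j$.

**Step 2: differentiating $G$.** View $G$ as a polynomial on the fibres of $E$. Its fibrewise derivative of order $M$ is a section
$$\Theta\quad\text{of}\quad\lambda^a\otimes\mathcal O(b-M)\otimes\operatorname{Sym}^ME^\vee ,$$
regular over $\overline{\mathcal M}_g\setminus\bigcup_{i\ge1}\Delta_i$.

Along $S_j$, the section $\Theta$ equals $M!$ times the image of $\sigma_j$ under the map induced by the evaluation $E\otimes\mathcal O(1)\to\mathcal N$. By (∗), this evaluation is onto at a general point of $S_j^1$. Hence $\Theta|_{S_j}$ vanishes to order exactly $e$ along $S_j^1$. Let $s$ be a local equation of $\Delta_0$. Then $\Theta_0=(\Theta|_{S_j}/s^e)|_{S^1_j}$ is a nonzero section of
$$\lambda^a\otimes\mathcal O(b-M)\otimes\operatorname{Sym}^ME^\vee\otimes\mathcal O(-e\delta_0).\tag{3.1}$$

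**Step 3: the test variety.** Choose $X'$ and $\Xi$ coming from a general point of $S_j^1$, and choose a general $B$ as in Section 2.4. By (∗), the spaces $H^0(K_{X'}+y+y'-2\Xi)$ form a subbundle $V\subset E|_B$ of rank $r=g-2j$.

The quotient $E|_B/V$ is the sum of the $1$-jets of $K_{X'}+y+y'$ at the $x_i$. Each of these rank two bundles has degree $2\beta$, so $\deg V=-2j\beta$.

Let $R=\mathbb P(V)$, a smooth variety of dimension $r$, and let $F$ be the class of a fibre of $R\to B$. Then
$$H^r=2j\beta,\qquad H^{r-1}\cdot F=1.\tag{3.2}$$
The class $H$ is nef on $R$, because $V^\vee$ is a quotient of $E^\vee|_B$, which is nef by Lemma 2.3. A dense open subset of $R$ maps to $S^1_j$. By our general choices, $\Theta_0$ pulls back to a nonzero rational section of (3.1) on $R$.

**Step 4: the poles of $\Theta_0$.** Call a point of $B$ *special* if $y$ or $y'$ lies in $\Xi$. There are $j\beta$ special points. We claim that $\Theta_0$ has poles only along the fibres over the special points, and that these poles have order at most $2e$.

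Let $u$ be a coordinate on $B$ at a given point. Plumbing the node by $zw=s$ gives a family of curves over a neighbourhood of the origin in the $(u,s)$-plane.

Suppose first that the point is not special. The $x_i$ extend to sections, and the conditions of vanishing doubly at these sections remain independent. So $R$ extends locally to a projective bundle over the $(u,s)$-plane, which maps to $S_j$ near a general point of $R$. The pullback of $\Theta$ to this smooth space is regular. It is divisible by $s^e$, since this can be checked at a general point of $\{s=0\}$. Hence $\Theta_0$ is regular on this part of $R$.

Suppose now that the point is special, say $y=x_1$. Let $z$ be the coordinate on the branch of $y$. By transversality we may take $u=z(x_1)$. Make the base change $s=u^2v$, and extend $x_1$ to the section $(z,w)=(u,uv)$. Near the node, write a section of $E$ as $\varphi(z,w)\,dz/z$, with $\varphi$ holomorphic in $z$, $w$ and the parameters. For $u\neq0$, vanishing doubly at $x_1$ amounts to
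$$\varphi(u,uv)=0,\qquad(\partial_z\varphi-v\,\partial_w\varphi)(u,uv)=0 .$$
These equations are holomorphic in $(u,v)$, and for $v=0$ they express vanishing on the divisor $2x_1$ of $X'$. Together with the conditions at the other $x_i$, they define a subbundle over the $(u,v)$-plane that extends $V$.

As before, the pullback of $\Theta$ to its projectivization is regular and divisible by $v^e$. Since $s^e=u^{2e}v^e$, the section $u^{2e}\Theta_0$ is regular. This proves the claim.

**Step 5: the zeros of $\Theta_0$.** On $B\times X'$, let $K'$ be the pullback of $K_{X'}$, let $Y$ be the sum of the graphs of $y$ and $y'$, and put $L=K'+Y-2\Xi$. Let $I\subset R\times X'$ be the locus where the tautological section of $L\otimes\mathcal O(1)$ has vanishing $1$-jet along $X'$.

By (∗), $I$ is a $\mathbb P^{r-3}$-bundle over the complement of a finite subset of $B\times X'$. Its fibres over that finite set have dimension $r-2$. Every component of $I$ has dimension at least $r-1$, so $I$ is irreducible of dimension $r-1$ and generically reduced. Its class is therefore $(H+L)(H+L+K')$.

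By Step 1, a general point of $I$ is a differential in $S^1_{j+1}$. Hence $I$ maps birationally onto a prime divisor $D'\subset R$, which dominates $B$.

The line bundle $L$ has degree $2g-2-2j$ on $X'$. We also have
$$K'\cdot Y=-Y^2=(2g-4)\beta,\qquad\Xi\cdot Y=j\beta,\qquad K'^2=K'\cdot\Xi=\Xi^2=0 .$$
Pushing the class of $I$ forward to $R$ gives
$$[D']=(6g-8-4j)H+(4g-8-4j)\beta F.\tag{3.3}$$

At a general point of $D'$, use the coordinates $s,t_1,\dots,t_{j+1}$ of Lemma 2.1. There $G$ lies in the ideal $(t_1,\dots,t_{j+1})^{M_{j+1}}$, so $\Theta$ lies in $(t_1,\dots,t_{j+1})^{M_{j+1}-M}$. The restriction of $\Theta$ to $\{t_1=\dots=t_j=0\}$ is thus divisible by both $t_{j+1}^{M_{j+1}-M}$ and $s^e$. It follows that $\Theta_0$ vanishes to order at least $M_{j+1}-M$ along $D'$.

**Step 6: conclusion.** By Lemma 2.3, $\lambda^a\otimes\operatorname{Sym}^ME^\vee$ has a filtration over $B$ with trivial graded pieces of rank one. Take the smallest step of this filtration that contains $\Theta_0$, and project to its graded piece. This gives a nonzero rational section of a line bundle, satisfying the bounds of Steps 4 and 5. Hence the numerical class
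$$(b-M)H+e(2g-4)\beta F+2ej\beta F-(M_{j+1}-M)[D']$$
is effective. Its intersection with $H^{r-1}$ is nonnegative, since $H$ is nef. By (3.2) and (3.3), this is the stated inequality multiplied by $\beta$. ∎

## 4. The principal stratum

**Proof of Theorem 1.3.** Fix an integer $J$ such that
$$\sum_{j=1}^{J-1}\frac1{450\,j}>40 .$$
Every lower bound imposed on $g$ below depends only on $J$. In particular, we assume that Propositions 3.2 and 3.3 apply for all $j\le J$.

Let $G$ be a nonzero form, vanishing to order $p$ along $D$. Replacing $G$ by $G^N/\tau^p$ multiplies $4b-(g-1)a$ by $N$, and gives a form that does not vanish identically on $D$. It therefore suffices to prove that $G$ is constant if
$$M_1=0\quad\text{and}\quad4b\ge(g-1)a .$$
Restricting to a general fibre of $\mathbb P_g$ shows that $b\ge0$.

Suppose that $a\le0$. In Proposition 3.2 with $j=0$, the left side is then nonnegative and the right side is nonpositive. This forces $a=b=0$. So $G$ is a regular function on $\mathcal M_g$. It is constant, since the boundary of the Satake compactification has codimension at least two.

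Suppose now that $a>0$. We derive a contradiction. Put $m=a/24$ and
$$\nu_j=\frac{b-\frac23M_j}{m}-\Big(6g-6-\frac23j\Big),\qquad h_j=2-\frac{e_j}m\le2 .$$
Proposition 3.2 reads $\nu_j\le c_jh_j$. Consequently, for $0\le j\le J$,
$$\nu_j\le40,\qquad\text{and}\qquad h_j\ge\tfrac1{30}\ \text{ whenever }\ \nu_j\ge\tfrac23.\tag{4.1}$$
By assumption $\nu_0\ge0$. Since $M_1=0$, we get $\nu_1=\nu_0+\frac23\ge\frac23$. We also have $b/m=6g-6+\nu_0\le6g+34$.

Let $1\le j<J$, and suppose that $\nu_j\ge\frac23$. Then $0\le e_j/m\le2-\frac1{30}$ by (4.1), and Proposition 3.3 gives
$$\frac{M_{j+1}-M_j}m\le\frac{\big(12j+4-\frac1{15}\big)g+72j}{(12j+4)g-8j^2-20j-8}.$$
As $g\to\infty$, the right side tends to $1-\frac1{180j+60}$. So for $g$ large it is at most $1-\frac1{300j}$, for all $1\le j<J$. Therefore
$$\nu_{j+1}=\nu_j+\frac23\Big(1-\frac{M_{j+1}-M_j}m\Big)\ge\nu_j+\frac1{450\,j}.$$
In particular $\nu_{j+1}\geq\frac23$, so the argument applies successively to $j=1,\dots,J-1$. It gives $\nu_J>40$, which contradicts (4.1). ∎

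**Proof of Theorem 1.2.** Let $F\neq0$ be a regular function of degree $d\ge0$ on the principal stratum. It is a section of $\mathcal O(d)$ on $\mathbb P_g\setminus D$. For $p$ large, $F\tau^p$ is a form of weight $(24Np,\ d+(6g-6)Np)$. Theorem 1.3 gives $d=0$.

So the equality case of Theorem 1.3 applies, and the divisor of $F$ on $\mathbb P_g$ is a multiple of $D$. This multiple is zero, because $D$ has positive degree on the fibres. Thus $F$ is a regular function on $\mathbb P_g$, hence on $\mathcal M_g$, and it is constant. ∎

## 5. Differentials with arbitrary singularities

Fix $\gamma\geq 4$ as in Theorem 1.2. Let $g\ge3\gamma-1$, and let $\Omega^k\mathcal M_g(\mu)$ be a nonempty stratum. We degenerate it so that all its singularities lie on a fixed curve, attached to a variable differential of the principal stratum in genus $\gamma$.

### 5.1. The fixed piece

**Lemma 5.1.** *There is a curve $X_1$ of genus $g-3\gamma+3$ with a $k$-differential $\xi_1$, primitive if $k=2$, whose singularities are those prescribed by $\mu$ together with $2\gamma-2$ further poles of order $3k$ and residue zero.*

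*Proof.* The orders add up to $k\big(2(g-3\gamma+3)-2\big)$, and the genus is at least two. In such genus, Gendron and Tahar prove that every admissible tuple of residues is realized in every stratum with poles. This is [GT21a, Théorème 1.1] for $k=1$ and [GT21b, Théorème 1.1] for $k=2$.

Here admissible means nonzero at the poles of order $k$ and, when $k=1$, of sum zero. At the poles of $\mu$, prescribe the residues of some differential of type $\mu$. At the other poles, prescribe zero. ∎

Fix $(X_1,\xi_1)$. At the $i$-th added pole, fix a coordinate $v_i$ in which $\xi_1=\big(d(v_i^{-2}/2)\big)^k$. Such a coordinate exists because the residue vanishes.

### 5.2. Plumbing

Let $T$ be the space of tuples $x=(X_0,\omega,u_1,\dots,u_{2\gamma-2})$, where:

- $(X_0,\omega)$ lies in the principal stratum of genus $\gamma$, and its zeros are ordered;
- $u_i$ is a coordinate centred at the $i$-th zero, with $\omega=d(u_i^2/2)$.

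Each $u_i$ is unique up to sign, and such a tuple has no automorphism. So $T$ is a variety, finite and étale over the principal stratum. The group $\mathbb C^*$ acts on it by $c\cdot(X_0,\omega,u_i)=(X_0,c^2\omega,cu_i)$.

For $x\in T$ and small $t\ne0$, plumb $X_0$ to $X_1$ by the equations $u_iv_i=t$. The resulting curve has genus
$$\gamma+(g-3\gamma+3)+(2\gamma-3)=g .$$
On the annuli we have $\omega^k=t^{2k}\xi_1$. These two differentials therefore glue to a differential of type $\mu$, which is primitive if $k=2$. Let $\Phi(x,t)\in\mathbb P\Omega^k\mathcal M_g(\mu)$ be its class. By construction,
$$\Phi(c\cdot x,\,ct)=\Phi(x,t).\tag{5.1}$$

**Proposition 5.2.** *Let $x\in T$, and let $U$ be the component containing $\Phi(x,t)$ for small $t\ne0$. Every regular function $f$ on $U$ remains bounded along $\Phi(x,t)$ as $t\to0$. In particular, $U$ is not affine.*

*Proof.* Let $T_0$ be the connected component of $x$ in $T$. We first show that
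$$f\circ\Phi=\sum_{l\ge l_0}f_l\,t^l,\qquad\text{with }f_l\text{ algebraic regular functions on }T_0.\tag{5.2}$$

Modulo any power of $t$, the plumbing depends only on the Taylor series of the $u_i$ and $v_i$. The coefficients of $u_i$, in any algebraic local parameter, are regular functions on the corresponding open subset of $T_0$. So over an affine open set $\operatorname{Spec}A\subset T_0$, plumbing defines compatible pointed stable curves with $k$-differentials over the rings $A[t]/(t^n)$.

By Grothendieck's existence theorem, these come from a family over $A[[t]]$. After inverting $t$, the curve is smooth and the differential has type $\mu$. We obtain a morphism $\operatorname{Spec}A((t))\to U$, which at each point of $\operatorname{Spec}A$ is the expansion of $\Phi$ in $t$. Pulling back $f$, and covering $T_0$ by finitely many affine open sets, proves (5.2).

By (5.1), we have $f_l(c\cdot x')=c^{-l}f_l(x')$ for all $x'\in T_0$. Suppose that $f_l\ne0$ for some $l<0$. The norm of $f_l$ under the finite étale map from $T_0$ to the principal stratum is then a nonzero regular function of positive degree. This contradicts Theorem 1.2. Hence $f_l=0$ for all $l<0$, and $f$ is bounded along the arc.

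As $t\to0$, the underlying curve of $\Phi(x,t)$ tends to a nodal curve, so $\Phi(x,t)$ leaves every compact subset of $U$. If $U$ were a closed subvariety of an affine space, some coordinate function would be unbounded along this arc. ∎

### 5.3. Reaching every component

**Proof of Theorem 1.1.** A hyperelliptic component is, up to finite maps, a moduli space $\mathcal M_{0,n}$. It is therefore affine (see [Che19]). By Proposition 5.2, it remains to show that every other component contains an arc $\Phi(x,t)$.

Choose $x$ with $X_0$ non-hyperelliptic. A limit of hyperelliptic curves cannot contain $X_0$ as a component, so $\Phi(x,t)$ lies in a non-hyperelliptic component. In the genera considered, the non-hyperelliptic components are as follows.

- For $k=2$, there is exactly one [Lan08, CG22].
- For $k=1$, either there is exactly one, or there are two, distinguished by the parity of the spin structure [KZ03, Boi15].

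So we only need to obtain both parities in the last case. The parity is
$$\sum_i(\operatorname{ind}\alpha_i+1)(\operatorname{ind}\alpha_i'+1)\pmod 2,$$
where $(\alpha_i,\alpha'_i)$ is a geometric symplectic basis and $\operatorname{ind}$ is the winding number in the flat structure. If the poles are two simple poles, one first glues the corresponding cylinders together.

Take for $\alpha_1$ the core of the first plumbing annulus. It is nonseparating, because there are at least two annuli. It has index $\pm2$, because the flat coordinate there is $u_1^2/2$.

Replacing $u_1$ by $-u_1$ amounts to cutting along $\alpha_1$ and regluing after half a turn. This changes the index of $\alpha'_1$ by $\pm1$ and leaves the other indices unchanged. Since $\operatorname{ind}\alpha_1+1$ is odd, the parity changes. Both components are therefore reached. ∎

## 6. Applications

### 6.1. Effective divisors on the Hodge bundle

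**Proof of Corollary 1.4.** By Harer's theorem [Har83], $\lambda$ and $H$ form a basis of $\operatorname{Pic}(\mathbb P_g)\otimes\mathbb Q$. If $a\lambda+bH$ is effective, then $b\ge0$ by restriction to a general fibre, and $4b\le(g-1)a$ by Theorem 1.3.

Both boundary rays of this cone are effective. The first is represented by Siegel modular forms, and the second by $D$. Finally, a section of $\mathcal O(pD)$ is a regular function on $\mathbb P_g\setminus D$, so it is constant by Theorem 1.2. ∎

### 6.2. Unprojectivized strata

**Proof of Corollary 1.5.** The group $\mathbb C^*$ acts on a component of $\Omega^k\mathcal M_g(\mu)$ with finite stabilizers, so all its orbits are closed. If the component were affine, its geometric quotient would be the spectrum of its ring of invariants. The projectivized component would then be affine, contrary to Theorem 1.1. ∎
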